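\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\abs}[1]{\lvert #1 \rvert}
\newcommand{\norm}[1]{\lVert #1 \rVert}
\newcommand{\jap}[1]{\langle #1 \rangle}
\newcommand{\pd}{\partial}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\DeclareMathOperator{\divergence}{div}
\renewcommand{\div}{\divergence}
\renewcommand{\bar}{\overline}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title{Uniqueness in Calder\'on's problem with half-H\"older conductivities}
\author{Claude}
\date{Autonomous unpublished manuscript}
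\begin{abstract}
We prove uniqueness for Calder\'on's problem in a Lipschitz domain
$\Omega\subset\R^d$, $d\geq3$, for conductivities in
$C^{0,1/2}(\bar\Omega)$. Measurements on any open part of the boundary
suffice. We also show that for such local measurements the exponent
$1/2$ is optimal.
\end{abstract}
\maketitle

\section{Introduction}
Calder\'on's problem~\cite{Cal} is to determine the conductivity of a
body from voltages and currents at its surface. Let $\Omega\subset\R^d$
be a bounded Lipschitz domain, and let $\gamma$ be a positive continuous
function on $\bar\Omega$. A voltage $f\in H^{1/2}(\pd\Omega)$ induces the
potential $u_f\in H^1(\Omega)$ with trace $f$ that solves
\[L_\gamma u:=\div(\gamma\nabla u)=0.\]
The Dirichlet-to-Neumann map is given by
\[\jap{\Lambda_\gamma f,f'}=\int_\Omega\gamma\nabla u_f\cdot\nabla u_{f'}\,dx.\]
For an open set $\Gamma\subset\pd\Omega$, we write $\Lambda_\gamma^\Gamma$
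for the restriction of this form to $f,f'$ supported in $\Gamma$. The
question is how regular $\gamma$ must be for $\Lambda_\gamma$, or
$\Lambda_\gamma^\Gamma$, to determine it.

For $d\geq3$ and full data, Sylvester and Uhlmann~\cite{SU} proved
uniqueness for smooth conductivities. The regularity was lowered to about
$3/2$ derivatives in~\cite{Bro,PPU}. Haberman and Tataru~\cite{HT} reached
$C^1$ conductivities and Lipschitz conductivities close to a constant, and
Caro and Rogers~\cite{CR} removed the smallness condition. The class
$W^{1,d}$ was treated in~\cite{Hab,CJLT1}. Below one derivative,
Liu~\cite{Liu} proved uniqueness in $C^{0,\alpha}$ for $d=3$ and
$\alpha>0.8146\ldots$. Chen, Jiang, Liu and Tao~\cite{CJLT2} obtained
$\alpha>\sqrt3-1$ for all $d\geq3$, and announced $\alpha>11/16$ for $d=3$.
They also treat uniformly elliptic $W^{1,2}$ conductivities, a class that
our theorem does not contain. Uniqueness fails for bounded measurable
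conductivities~\cite{OA1,CJLT2}. For local data there are results under
geometric conditions on the boundary~\cite{KSU,Isa}, and an arbitrary
$\Gamma$ was recently allowed for smooth conductivities in~\cite{OA2}.

Our main theorem lowers the H\"older exponent to $1/2$ in all dimensions
$d\geq 3$. It needs no smallness and no condition on $\Gamma$.

\begin{theorem}\label{main}
Let $\Omega\subset\R^d$, $d\geq3$, be a bounded Lipschitz domain, and let
$\Gamma\subset\pd\Omega$ be open and nonempty. If
$\gamma_1,\gamma_2\in C^{0,1/2}(\bar\Omega)$ are positive and
$\Lambda_{\gamma_1}^\Gamma=\Lambda_{\gamma_2}^\Gamma$, then
$\gamma_1=\gamma_2$. In particular, $\Lambda_{\gamma_1}=\Lambda_{\gamma_2}$
implies $\gamma_1=\gamma_2$.
\end{theorem}

The exponent in this statement cannot be lowered.

\begin{theorem}\label{sharp}
Let $\Omega,\Gamma$ be as above, with $\bar\Gamma\neq\pd\Omega$. There are
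distinct positive functions
$\gamma_1,\gamma_2\in\bigcap_{\alpha<1/2}C^{0,\alpha}(\bar\Omega)$ with
$\Lambda_{\gamma_1}^\Gamma=\Lambda_{\gamma_2}^\Gamma$.
\end{theorem}

Theorem~\ref{sharp} does not cover full data. We do not know whether
$\Lambda_\gamma$ determines $\gamma\in C^{0,\alpha}$ when $\alpha<1/2$.

The full-data results above rest on complex geometrical optics solutions.
We work instead with Green functions, as in~\cite{LU}, and our outline is
that of~\cite{OA2}. Suppose that the conductivities agree in an open set
$U$ and that their Green functions $G_1,G_2$ agree in $U\times U$. Put
$K(x,y)=G_1(x,y)$ if $y\in U$, and $K(x,y)=G_2(x,y)$ if $x\in U$. This
kernel solves the first equation in $x$ and the second in $y$. One
continues it towards the diagonal, and its flux through small spheres then
defines an operator $\cT$ that takes solutions of the first equation to
solutions of the second. The kernel $K$, the operator $\cT$ and the plan of
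shrinking the spheres all appear in~\cite{OA2} for smooth coefficients. Our
task is to find estimates that hold in $C^{0,1/2}$.

The first main idea concerns the continuation. At frequency $\tau$, the
operator $L_\gamma$ is a perturbation of the Laplacian of relative size
$\tau^{-1/2}$. A Carleman weight with Hessian $b$ absorbs perturbations of
size $(b/\tau)^{1/2}$; convexity is used in this way in~\cite{CR,Liu}. On
the boundary of a tube of radius $t$ around the diagonal, the available
Hessian is $1/t$ across the diagonal, but only $t$ along it. This looks too
small. However, the perturbation is essentially a derivative along the
diagonal, and as a result only the geometric mean of the two quantities
matters. We can therefore continue $K$ to all $x\neq y$ near a point of
$\pd U$.

This could leave an essential singularity on the diagonal. The second main
idea is to measure $\abs{x-y}$ in a metric of negative curvature. The
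level sets of the distance are characteristic for the ultrahyperbolic
operator $\Delta_x-\Delta_y$, and an energy identity shows that $K$ grows
at most like $\exp(c\log^2\abs{x-y})$ with $c$ small. At this rate of
growth $\cT$ is close to a constant coefficient operator at small scales.
Since $\cT$ is invertible, it must then be the identity.

For Theorem~\ref{sharp} we show that unique continuation fails for scalar
conductivities below the exponent $1/2$, at which Liu~\cite{Liu} proved
that it holds. The construction is modeled on the anisotropic examples of
Pli\'s~\cite{Pli} and Miller~\cite{Mil}. The passage from such an example
to nonuniqueness with local data follows~\cite{DKN}.

\section{Carleman estimates}
Write $\gamma=e^{2\beta}$ with $\beta$ bounded on $\R^d$. Let $\tau$ be
large, and suppose that
\[\abs{\beta(x)-\beta(x')}\leq\kappa\abs{x-x'}^{1/2}\quad
\text{for }\abs{x-x'}\leq1/\tau,\qquad \delta:=\kappa\tau^{-1/2}\leq1.\]
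When $\tau\to\infty$ only small distances matter. In that case we may cut
$\beta$ off, or add a smooth function to it, with an arbitrarily small
change in $\kappa$.

Fix a radial function $\phi\in C_0^\infty(B_1)$ with integral one, and
write $\phi_\tau=\tau^d\phi(\tau\,\cdot)$. By Newton's theorem,
$u-\phi*u=\Phi*\Delta u$ for a function $\Phi$ supported in $B_1$. As
in~\cite{PPU}, we smooth $\beta$ before the Liouville substitution. Thus we
set $\beta^\tau=\phi_\tau*\beta$ and define $V$ by
\[e^{-\beta^\tau}L_\gamma e^{-\beta^\tau}=\Delta-\tau^2V.\]
We say that an operator has \emph{size} $\delta$ if it is a sum of terms
$(\pd/\tau)^\alpha c\,(\pd/\tau)^{\alpha'}$ with
$\abs\alpha,\abs{\alpha'}\leq1$ and $\norm c_{L^\infty}\lesssim\delta$.

\begin{lemma}\label{structure}
The operator $V$ has size $\delta$, and
$V=V_0+\sum_{i=1}^d[\pd_i/\tau,V_i]$, where $V_1,\dots,V_d$ have size
$\delta$ and $V_0$ has size $\delta^2$.
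\end{lemma}
\begin{proof}
With $a=e^{2(\beta-\beta^\tau)}$ we have
\[\tau^2\int(Vu)v=\int(a-1)\nabla u\cdot\nabla v
-a\nabla\beta^\tau\cdot\nabla(uv)+a\abs{\nabla\beta^\tau}^2uv.\]
Here $\abs{\beta-\beta^\tau}+\tau^{-1}\abs{\nabla\beta^\tau}\lesssim\delta$.
So $V$ has size $\delta$, and up to size $\delta^2$ it equals
$\tau^{-2}(\Delta\beta^\tau-2\div(\beta-\beta^\tau)\nabla)$. Now
$\beta-\beta^\tau=\tau^{-1}\div F$ with $F=(\nabla\Phi)_\tau*\beta$, and
$\abs F\lesssim\delta$ because $\nabla\Phi$ is integrable with mean zero.
Take $V_i=\tau^{-1}\pd_i\beta^\tau-2\tau^{-2}\div F_i\nabla$.
\end{proof}

We use the semiclassical calculus with parameter $1/\tau$~\cite{Zwo}. Let
$E=(1-\tau^{-2}\Delta)^{1/2}$, and give $H^s$ the norm $\norm{E^su}_{L^2}$.
A vector $\zeta\in\mathbb C^d$ is \emph{null} if $\zeta\cdot\zeta=0$. Below,
$c_*$ is a sufficiently small constant depending only on $d$ and $C_1$.

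\begin{lemma}\label{carleman}
Let $D$ be a bounded convex domain, and let $\psi$ be smooth near $\bar D$.
Suppose that on $\bar D$ we have $C_1^{-1}\leq\abs{\nabla\psi}\leq C_1$, and
$\psi''(\zeta,\bar\zeta)\geq b$ whenever $\zeta=\xi+i\nabla\psi$ is null. If
$\kappa^2\leq c_*b$, then for large $\tau$ and $v$ supported in $\bar D$,
\[\norm v_{H^1}\lesssim\tau^{1/2}
\norm{e^{\tau\psi}(V-\tau^{-2}\Delta)e^{-\tau\psi}v}_{H^{-1}}.\]
\end{lemma}
\begin{proof}
Extend $\psi$ to $\R^d$ with $\abs{\nabla\psi}\leq2C_1$ and bounded higher
derivatives. The operator
$B=-\tau^{-2}E^{-1}e^{\tau\psi}\Delta e^{-\tau\psi}E^{-1}$ has principal
symbol $a=\jap\xi^{-2}\zeta\cdot\zeta$. That of $\tau[B^*,B]$ is
$-i\{\bar a,a\}$, which equals $8\jap\xi^{-4}\psi''(\zeta,\bar\zeta)$ where
$a=0$. Hence $M\abs a^2-i\{\bar a,a\}\gtrsim b$ over $\bar D$ if $M$ is
large. For $g=Ev$, G\aa rding's inequality gives
\[\tau\norm{Bg}^2\geq M\norm{B^*g}^2+\tau\jap{[B^*,B]g,g}\gtrsim b\norm g^2.\]
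The operator $e^{\tau\psi}Ve^{-\tau\psi}\colon H^1\to H^{-1}$ has norm
$\lesssim\kappa\tau^{-1/2}$, and is absorbed.
\end{proof}

Replacing $\psi$ by $\lambda^{-1}e^{\lambda\psi}$ near a zero of $\psi$
makes $b$ as large as we wish. Carleman's classical argument therefore
gives \emph{unique continuation}, which is contained
in~\cite[Theorem 1.2]{Liu}: if $\gamma$ is positive and locally
$C^{0,1/2}$ on a connected open set, then a solution of $L_\gamma u=0$ that
vanishes on a ball vanishes identically.

We now take two conductivities and two variables $x,y\in\R^d$. The
operators $L_1=L_{\gamma_1}$, $\nabla_1,\Delta_1,E_1,V^{(1)}$ act in $x$,
and those with index $2$ act in $y$. The derivative along the diagonal is
\[T=\nabla_1+\nabla_2.\]
In Lemma~\ref{structure} we may replace $\pd_i$ by $T_i$.

A \emph{separate solution} is a function $K\in H^1_{\mathrm{loc}}$ with
$L_1K=L_2K=0$. It solves the conductivity equation in $\R^{2d}$ with
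coefficient $\gamma_1(x)\gamma_2(y)$, so Schauder estimates and unique
continuation apply. Caccioppoli's inequality in $y$, applied to difference
quotients in $x$, shows that $\nabla_1\nabla_2K\in L^2_{\mathrm{loc}}$.

Let $H^{s,s'}$ have the norm $\norm{E_1^sE_2^{s'}u}_{L^2}$, and consider the
complex
\[H^{1,1}\xrightarrow{\bL}H^{-1,1}\oplus H^{1,-1}\xrightarrow{\bL}H^{-1,-1},\]
\[\bL v=(L_1v,L_2v),\qquad \bL(f_1,f_2)=L_1f_2-L_2f_1.\]
Given a weight $\theta(x,y)$, define $\bL_\tau$ in the same way from
\[A_j=e^{\tau\theta}(V^{(j)}-\tau^{-2}\Delta_j)e^{-\tau\theta}.\]
The two complexes are conjugate, by multiplication with $e^{\tau\theta}$,
powers of $-\tau^2$, and the factors $e^{\pm\beta_j^\tau}$. These last
factors are uniformly bounded on our spaces.

For $b>0$ and $0<\eta\leq C_1$, set
\[m(\xi_1,\xi_2)^2=\eta+\frac{\abs{\xi_1+\xi_2}^2}{1+\abs{\xi_1+\xi_2}^2}.\]
We call $\theta$ \emph{admissible} at a point if
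$C_1^{-1}<\abs{\nabla_j\theta}<C_1$ for $j=1,2$, if
$\kappa^2\leq c_*b\eta$, and if
\begin{equation}\label{levi}
\theta''(v,\bar v)>b\,m^4(\abs{\alpha_1}^2+\abs{\alpha_2}^2),\qquad
v=(\alpha_1\zeta_1,\alpha_2\zeta_2)\neq0,
\end{equation}
whenever both $\zeta_j=\xi_j+i\nabla_j\theta$ are null and
$\alpha_j\in\mathbb C$. Taking $\alpha_2=0$ and choosing the sign of $\xi_2$
so that $m\gtrsim1$, we see that Lemma~\ref{carleman} then applies to
$\theta(\cdot,y)$. The same holds for $\theta(x,\cdot)$.

\begin{lemma}\label{system}
Let $D\subset\R^{2d}$ be a bounded convex domain, and let $\theta$ be
admissible on $\bar D$ with fixed $b,\eta$. For large $\tau$ and
$f=(f_1,f_2)$ supported in a fixed compact subset of $D$,
\[\norm f\lesssim\tau^{1/2}(\norm{\bL_\tau f}+\norm{\bL_\tau^*f}).\]
\end{lemma}
\begin{proof}
Extend $\theta$ as before, and identify all the spaces with $L^2$ by the
multipliers $E_1^{\pm1}E_2^{\pm1}$. The operator $A_1$ depends on $y$, and
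$A_2$ on $x$, only through $\theta$. So up to errors of norm $O(\tau^{-1})$,
each $A_j$ becomes $E_j^{-1}A_jE_j^{-1}=B_j+W_j$, where $B_j$ comes from
$\Delta_j$ and $W_j$ from $V^{(j)}$. Let $g$ correspond to $(f_2,-f_1)$, and
put $\mathcal Dg=(B_1g_1+B_2g_2,\,B_1^*g_2-B_2^*g_1)$. As in the $L^2$
theory of $\bar\pd$~\cite{Hor}, we have
\[\norm{\mathcal Dg}^2=\sum_{j,l}\norm{B_j^*g_l}^2
+\sum_{j,l}\jap{[B_j^*,B_l]g_l,g_j}.\]
Where the symbols of $B_1$ and $B_2$ both vanish, $\tau[B_j^*,B_l]$ has
principal symbol
$8\jap{\xi_j}^{-2}\jap{\xi_l}^{-2}\theta''(\bar\zeta_j,\zeta_l)$. Thus
\eqref{levi} and G\aa rding's inequality for matrix symbols give
$b\norm{m^2g}^2\lesssim\tau\norm{\mathcal Dg}^2$, where $m$ is now a Fourier
multiplier. Since $m^{-1}$ commutes with $\mathcal D$ and with cutoffs up
to $O(\tau^{-1})$, we may replace $g$ by $m^{-1}g$ and obtain
\begin{equation}\label{free}
b^{1/2}\norm{mg}\leq C\tau^{1/2}\norm{m^{-1}\mathcal Dg}+o(1)\norm g,
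\end{equation}
with $C=C(d,C_1)$.

Let $W$ be $W_1$ or $W_2$. By Lemma~\ref{structure},
$W=\sum_i[T_i/\tau,W'_i]+O(\tau^{-1})$, where $W$ and $W_i'$ have norm at
most $C\delta$. Put $S=(1-\tau^{-2}T\cdot T)^{-1}$ and split
\[W=SWS+(1-S)WS+W(1-S).\]
The multipliers $m^{-1}(1-S)$ and $m^{-1}ST_i/\tau$ have norm at most $1$,
and $m^{-1}$ has norm at most $\eta^{-1/2}$. Using the commutator form of
$W$ in the first term, we get
\[\tau^{1/2}\norm{m^{-1}Wm^{-1}}\leq C\kappa\eta^{-1/2}+o(1).\]
The same holds for $W^*$. Since $\kappa^2\leq c_*b\eta$, these terms are
absorbed by the left side of~\eqref{free}.
\end{proof}

\section{Extension of separate solutions}
We follow Ehrenpreis's proof of the Hartogs theorem~\cite{Ehr}, and solve
$\bL v=f$ with a support condition. Let $D=D_1\times D_2$ with $D_j$ bounded
and convex. A weight is \emph{split} if it has the form
$\psi_1(x)+\psi_2(y)$, where $\psi_j$ satisfies the hypotheses of
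Lemma~\ref{carleman} on $D_j$.

\begin{lemma}\label{solve}
Suppose that $\theta$ is split, or that it is admissible on $\bar D$ and
equal to a split weight outside a compact subset of $D$. Let
$f\in H^{-1,1}\oplus H^{1,-1}$ have compact support in $D$, with $\bL f=0$ in
$\{\theta>c\}$. Then in $\{\theta>c\}$ there is a solution
$v\in H^1_{\mathrm{loc}}$ of $\bL v=f$ that vanishes outside $\bar D$.
\end{lemma}
\begin{proof}
We restrict the complex to distributions supported in $\bar D$. We claim
that for large $\tau$,
\begin{equation}\label{exact}
\inf_v\norm{f-\bL_\tau v}\lesssim\tau^{1/2}\norm{\bL_\tau f}
\qquad\text{for all }f.
\end{equation}
Suppose first that $\theta$ is split. By Lemma~\ref{carleman}, $A_j$ has a
left inverse $R_j$ of norm $O(\tau^{1/2})$ that acts in one variable, and
such that $\Pi=1-A_1R_1$ is an orthogonal projection. Then
\begin{equation}\label{homotopy}
f=\bL_\tau R_1f_1+(-R_2\Pi\bL_\tau f,\ R_1\bL_\tau f),
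\end{equation}
which gives~\eqref{exact}.

In the second case, we may assume that $f$ is orthogonal to the range of
$\bL_\tau$. Write $1=\chi_0+\chi_1$, where $\chi_0\in C_0^\infty(D)$ and
$\theta$ equals the split weight near the support of $\chi_1$. These
cutoffs commute with $\bL_\tau$ and with the inner products up to
$O(\tau^{-1})$. Hence
\[\abs{\jap{\chi_jf,\bL_\tau v}}\lesssim\tau^{-1}\norm f\norm v,\qquad
\norm{\bL_\tau\chi_jf}\lesssim\norm{\bL_\tau f}+\tau^{-1}\norm f.\]
For $j=0$ the first bound holds with no condition on the support of $v$, so
Lemma~\ref{system} controls $\chi_0f$. For $j=1$ we apply~\eqref{homotopy}
to $\chi_1f$, with the split weight, and pair with $\chi_1f$. In both cases
\[\norm{\chi_jf}^2\lesssim\tau\norm{\bL_\tau f}^2
+\tau^{1/2}\norm{\bL_\tau f}\norm f+\tau^{-1/2}\norm f^2,\]
and~\eqref{exact} follows.

Now let $f$ be as in the statement. By~\eqref{exact} there are $v_\tau$,
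supported in $\bar D$, such that
$\norm{e^{\tau\theta}(f-\bL v_\tau)}\leq e^{\tau(c+o(1))}$.
Lemma~\ref{carleman}, applied in each variable, gives
\[\norm{e^{\tau\theta}(v_{\tau+1}-v_\tau)}_{H^1}\leq e^{\tau(c+o(1))}.\]
Thus $v_\tau$ converges locally in $\{\theta>c\}$ as $\tau\to\infty$ through
the integers, and the limit is the required solution.
\end{proof}

\begin{corollary}\label{hartogs}
Let $\theta$ be admissible at a point $p\in\R^{2d}$ with $\theta(p)=0$. A
separate solution $K$ defined in $\{\theta>0\}$ near $p$ extends to a
neighborhood of $p$.
\end{corollary}
\begin{proof}
Take $p=0$ and write $w=(x,y)$. Let $l+q$, with $l$ linear and $q$
quadratic, be the second order Taylor polynomial of
$\theta-\varepsilon\abs w^2$. It is admissible at $0$ if $\varepsilon$ is
small. Put
\[\tilde\theta=l(w)+\chi_0(w/r)q(w)+Mr^2\Psi(\abs w^2/r^2).\]
Here $\chi_0\in C_0^\infty(B_3)$ equals $1$ on $B_2$, and $\Psi$ is smooth
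and convex, zero on $[0,1/4]$, and of slope $1$ on $[1,\infty)$. Choose $M$
large and then $r$ small, and let $D_1=D_2=B_{4r}$. On $\bar D$ the gradient
of $\tilde\theta$ is close to $\nabla\theta(0)$. Its Hessian is at least
$q''$ for $\abs w\leq2r$, and at least $M$ for $\abs w\geq r$. So
$\tilde\theta$ is admissible, and it is split for $\abs w\geq3r$.

Let $\sigma$ be much smaller than $\varepsilon r^2$. In $B_{r/2}$ define
$f=\chi_1\bL(\chi K)$, where $\chi$ rises from $0$ to $1$ in
$\{\sigma<\theta<2\sigma\}$, and $\chi_1$ does so in
$\{-2\sigma<\tilde\theta<-\sigma\}$. There
$\theta-\tilde\theta\geq\varepsilon\abs w^2/2$, so $f$ has compact support in
$B_{r/2}$. Lemma~\ref{solve} with $c=-\sigma$ gives $v$ such that
$\chi K-v$ is a separate solution near $0$. Follow the ray in the direction
$\nabla\theta(0)$ inward from outside $\bar D$. By unique continuation, $v$
vanishes near the ray until we meet the support of $f$, and $\chi K-v=K$
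near the rest of it. Hence $\chi K-v$ extends $K$.
\end{proof}

\section{Continuation to the diagonal}\label{continuation}
Write $x=(x',x_d)$, and set
\[\cO=\{\abs{x'}<3,\ \abs{x_d}<2\},\qquad \cB=\{\abs x^2\leq4x_d\}.\]
Thus $\cB$ is a closed ball of radius $2$ with the origin on its boundary.
Let $G_j$ be a symmetric fundamental solution of $-L_{\gamma_j}$ in $\cO$.
Until the end of Lemma~\ref{identity} we assume that
\begin{equation}\label{standing}
\gamma_1=\gamma_2\text{ in }\cO\setminus\cB,\qquad
G_1=G_2\text{ in }(\cO\setminus\cB)^2,
\end{equation}
and that, at small distances, $\kappa$ is less than a sufficiently small
constant depending on $d$. Then
\[K=G_1\text{ for }y\notin\cB,\qquad K=G_2\text{ for }x\notin\cB\]
defines a separate solution away from $\cB\times\cB$ and the diagonal.

We will use tubes around the diagonal defined by the following metrics.
Given $a,\ell,\ell_0>0$ and $\nu\geq1$, define $t=t_\nu(x_d)$ for
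$x_d>-\ell_0$ by
\begin{equation}\label{metric}
t=ae^s,\qquad x_d+\ell_0=X(s):=\ell(e^s+2e^{s/\nu}).
\end{equation}
Let $\varrho=\varrho_\nu(x,y)$ be the distance in the metric $g=t^{-2}dx^2$,
and put
\[\epsilon=\abs{\nabla t}=t/X',\qquad \eta=\epsilon(X''/X')^{1/2},\qquad
\epsilon_0=a/\ell.\]
We have $0<X^{(j+1)}\leq X^{(j)}$ for all $j\geq0$. Also $X''\geq X'/\nu$,
$X''\geq\ell e^s$ and $X'^2\leq XX''$. It follows that
\begin{equation}\label{parameters}
\eta\leq\epsilon\leq\epsilon_0,\qquad \epsilon^2\leq\nu\eta^2,\qquad
\epsilon^3\leq\epsilon_0\eta^2,\qquad t\leq X\eta.
\end{equation}
The metric is complete, because $t\leq\epsilon_0X$. Its sectional curvatures
lie between $-(dt/dx_d)^2=-\epsilon^2$ and
$t\,d^2t/dx_d^2-(dt/dx_d)^2=-\eta^2$. So $\varrho$ is smooth off the
diagonal.

Suppose that $1\leq\varrho(x,y)\leq R$, and let constants depend on $R$ and
on an upper bound for $\epsilon_0$. Each of $t,\epsilon,\eta$ changes by a
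bounded factor along the geodesic from $y$ to $x$. Parallel transport along
it is $\cP=I+O(\epsilon)$. The second variation formula bounds
$\nabla^2\varrho(v,v)$ below by
$\int\abs{\dot{\mathcal J}}^2+\eta^2\abs{\mathcal J}^2$, where $\mathcal J$
is the Jacobi field whose end values are the components
$v_1^\perp,v_2^\perp$ of $v=(v_1,v_2)$ normal to the geodesic. Hence
\begin{equation}\label{hessian}
\nabla^2\varrho(v,v)\gtrsim\abs{v_1^\perp-\cP v_2^\perp}_g^2
+\eta^2\abs{v^\perp}_g^2.
\end{equation}

\begin{theorem}\label{offdiagonal}
The kernel $K$ extends as a separate solution to all pairs $x\neq y$ in a
neighborhood of the origin.
\end{theorem}
\begin{proof}
We first extend $K$ to pairs with $x_d$ near $1$ and $y$ near $0$. Let
\[D_1=\{\abs{x'}<\tfrac52,\ \abs{x_d-1}<\tfrac12\},\qquad
D_2=\{\abs{y'}<\tfrac52,\ \abs{y_d}<\tfrac14\},\]
\[\theta=e^{\lambda(x_1-40(x_d-1)^2)}+M(\abs y^2/8-y_d).\]
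Fix $\lambda$ and then $M$ large, depending on $d$. For small $\kappa$ this
weight is split. We have $\theta\leq e^{-8\lambda}$ on
$(\cB\times\cB)\cap\pd D$, and $\theta\geq e^{-3\lambda}$ when $x_d=1$ and
$y=0$. Let $\chi$ vanish near $\cB\times\cB$ and equal $1$ outside
$\cB'\times\cB'$, where $\cB'$ is a slightly larger ball. Let $\chi_1$ rise
from $0$ to $1$ in $\{e^{-6\lambda}<\theta<e^{-5\lambda}\}$. Apply
Lemma~\ref{solve} to $f=\chi_1\bL(\chi K)$ with $c=e^{-5\lambda}$.
Decreasing $y_d$ increases $\theta$ and keeps us outside $\cB'\times\cB'$, or
outside $\cB\times\cB$. By unique continuation along these lines,
$\chi K-v$ agrees with $K$ outside $\cB\times\cB$. So for some small
$\ell=\ell(d)$, the kernel extends to
\begin{equation}\label{cross}
\{\abs{x'}<\tfrac52,\ \abs{x_d-1}<\ell,\ \abs y^2<9\ell\}.
\end{equation}
The same holds with $x$ and $y$ exchanged.

Next take~\eqref{metric} with this $\ell$, with $\ell_0=\ell$ and with
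$a=20$. We claim that $\theta=t_0(\varrho^2-1)/2$ is admissible at each
point of $\cB\times\cB$ with $x_d,y_d\leq1$ and $\varrho=1$. Here $t_0$ is
the value of $t(x)$ at that point. Clearly $\abs{\nabla_j\theta}\sim1$. The
Christoffel terms of a conformal metric vanish on $(\zeta_j,\bar\zeta_j)$
when paired with $\nabla_j\theta$, because $\zeta_j$ is null. We may
therefore use the Riemannian Hessian in~\eqref{levi}. Up to positive factors
of size $1/t_0$, we can write $\zeta_1=\omega_1+in$ and
$\cP\zeta_2=\omega_2-in$, where $n=\nabla_1\varrho$ and $\omega_j\perp n$ are
unit vectors for $g$. Absorbing the ratio of these factors into $\alpha_2$,
we get from~\eqref{hessian}
\begin{align*}
t_0\,\theta''(v,\bar v)&\gtrsim\abs{\alpha_1+\alpha_2}^2
+\abs{\alpha_1\omega_1-\alpha_2\omega_2}_g^2+\eta^2\abs\alpha^2\\
&\gtrsim(\abs{\omega_1+\omega_2}_g^2+\eta^2)\abs\alpha^2.
\end{align*}
Now $\abs{\xi_1+\xi_2}\lesssim\abs{\omega_1+\omega_2}_g+\epsilon$, and
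$\epsilon^2\leq\epsilon_0\eta$ by~\eqref{parameters}. So~\eqref{levi} holds
with $b\sim1/t_0$. Then $b\eta\gtrsim1/X\gtrsim1$, and all the constants
depend only on $d$. This proves the claim for small $\kappa$.

Let $\cW_\nu$ be the set of pairs in $\{\abs{x'}<\frac52,\ -\ell<x_d<1\}$
with $\varrho_\nu>1$. Consider the set of $\nu\geq1$ for which $K$ extends to
$\cW_\nu$. It contains $1$, since $t_1\geq20/3$ on $\cB$ and so $\cW_1$
misses $\cB\times\cB$. Moving $x$ horizontally away from $y$ decreases no
$\varrho_\nu$, and eventually takes $x$ out of $\cB$. Hence the extensions
for different $\nu$ agree with each other, and with the one
to~\eqref{cross}, where they overlap. In particular the set of such $\nu$ is
closed.

To see that it is open, suppose that $K$ extends to $\cW_\nu$, and let
\[Z=\{(x,y)\in\cB\times\cB:\ x_d,y_d\leq1,\ \varrho_\nu\geq1\}.\]
Since $t_\nu\geq20$ for $x_d\geq2\ell$, a point of $Z$ with $x_d=1$ has
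$y_d<2\ell$, and lies in~\eqref{cross}. The case $y_d=1$ is symmetric. The
other points of $Z\setminus\cW_\nu$ are covered by Corollary~\ref{hartogs}.
Near such a point, $\cW_\nu$ and the complement of $\cB\times\cB$ are both
connected. If the latter is nonempty it meets the former, since
$\nabla_1\varrho$ and $\nabla_2\varrho$ are nonzero. So by unique
continuation the local extensions agree with $K$, and with each other after
shrinking their domains. Thus $K$ extends to a neighborhood of the compact
set $Z$, and therefore to $\cW_{\nu'}$ for $\nu'$ near $\nu$.

It follows that $K$ extends to every $\cW_\nu$. Since
$t_\nu\leq20(7/8)^\nu$ for $x_d\leq3\ell/4$, these sets cover all pairs
$x\neq y$ near the origin.
\end{proof}

\section{A growth estimate}
The continuation gives no bound for $K$ near the diagonal. To get one, we
use the metrics~\eqref{metric} with $\epsilon_0$ small. In this section
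$\kappa$ bounds the $C^{0,1/2}$ seminorms of $\beta_1,\beta_2$, and need not
be small. A \emph{cell} is a Euclidean ball $Q$ whose radius is the value of
$X'/100$ at its center.

\begin{lemma}\label{shell}
Let $R\geq100$, and let $\vartheta$ be small depending on $R$. Let $Q$ be a
cell. Suppose that $\epsilon_0\leq\vartheta$, that $\kappa^2X\leq\vartheta$
on $4Q$, and that $k\geq\nu/\vartheta$. If $K$ is a separate solution in
$4Q\times4Q$ off the diagonal and $1+1/k\leq r\leq R/4$, then
\begin{multline*}
\int_{\substack{y\in Q\\ r<\varrho<r+1/k}}\abs K^2\lesssim_R\vartheta^{1/2}
\int_{\substack{y\in2Q\\ r-1/k<\varrho<R}}(1+k\abs{\varrho-r})^{40}\abs K^2\\
+\vartheta^{1/2}k^{40}\eta^{-2}
\int_{\substack{y\in2Q\\ R/2<\varrho<R}}\abs K^2.
\end{multline*}
\end{lemma}
\begin{proof}
We take $K$ real, and rescale so that $t=1$ at the center of $Q$. Then $Q$
has radius $1/(100\epsilon)$. On $4Q$ we have $1/2\leq t\leq2$ and
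$\abs{\nabla^jt}\lesssim_j\epsilon^j$, and we may treat $\epsilon,\eta$ as
constants. By~\eqref{parameters}, the rescaled $\kappa$ and the other
parameters satisfy
\begin{equation}\label{small}
\kappa^2,\ \epsilon^2\leq\vartheta\eta,\qquad
\epsilon^3\leq\vartheta\eta^2,\qquad \epsilon^2\leq\vartheta k\eta^2.
\end{equation}
Normalize $K$ so that the right side of the asserted inequality equals
$\vartheta^{1/2}$. For $0\leq j<20$, let $r_j=r-(20-j)/(20k)$ and
\[\norm f_j=\norm{(1+k(\varrho-r_j))^{20-j}f}_{L^2(\varrho>r_j)}.\]
We write $f=O(M)$ if $\norm f_j\lesssim M$. Each interior estimate,
convolution or integration by parts below raises $j$ by one. There are
fewer than twenty successive steps, so we do not record $j$.

\emph{An energy identity.} We work in the metric $g\oplus g$. Let
$J_\pm=\operatorname{diag}(I,\pm I)$, $P_\pm=\div J_\pm\nabla$ and
$Y_\pm=\jap{J_\pm\nabla\varrho,\nabla}$. Let
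$W=(k(\varrho-r_j))_+^{39-2j}$, and let $W'$ be its derivative in $\varrho$.
For smooth $v$ with bounded support, integration by parts gives, for either
sign,
\begin{multline}\label{energy}
\int W'\big((Yv)^2-\tfrac12(Y\varrho)\jap{J\nabla v,\nabla v}\big)\\
+\int W\big(\nabla^2\varrho(J\nabla v,J\nabla v)
-\tfrac12(P\varrho)\jap{J\nabla v,\nabla v}\big)=-\int W\,Pv\,Yv.
\end{multline}
Take the minus sign. Then $Y_-\varrho=0$, and
$\abs{P_-\varrho}\lesssim\epsilon^3$. For the latter, rescale by $\epsilon$,
so that the metric is bounded in $C^\infty$. The Laplacian of the squared
distance in either variable is $2d+O(\abs{x-y}^2)$. The difference of the
two Laplacians is smooth and antisymmetric, and so it vanishes to third
order on the diagonal.

Write $\nabla^hv=\nabla_1v+\cP\nabla_2v$. Its component along the geodesic
is $Y_-v$. The Riemannian Laplacians are $t^2\Delta_i+O(\epsilon)\nabla$.
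Thus if $\nabla v=O(k)$ and $\Delta_1v,\Delta_2v=O(M)$,
then~\eqref{energy}, \eqref{hessian} and the Cauchy--Schwarz inequality give
\begin{equation}\label{slow}
\nabla^hv,\ \eta\nabla^\perp v
=O(k^{-1/2}M+\epsilon k^{1/2}+\epsilon^{3/2}k)
=O(k^{-1/2}M+\vartheta^{1/2}\eta k).
\end{equation}

\emph{First smoothing.} Let $\tau$ be a large fixed multiple of $k$, and set
\[u=\chi\,e^{\beta_1^\tau(x)+\beta_2^\tau(y)}K.\]
Here $\chi$ is the product of a cutoff in $y$, equal to $1$ on $Q$ and
supported in $\frac32Q$, and a cutoff in $\varrho$ that falls from $1$ to $0$
between $2R/3$ and $3R/4$. By Caccioppoli's inequality, $u=O(1)$ and
$\nabla u=O(k)$. The first cutoff has gradient $\lesssim\epsilon$. The second
varies only where our normalization makes $K=O(\eta)$. Hence
\begin{equation}\label{cutoffeq}
\Delta_iu=\tau^2V^{(i)}u+O(\epsilon k)+\div O(\epsilon).
\end{equation}
Let $\tilde u$ be the convolution of $u$ with a radial bump function in
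$\R^{2d}$ at scale $1/\tau$. The operator $u\mapsto u-\tilde u$ is
$\tau^{-2}\Phi_\tau*(\Delta_1+\Delta_2)$, with the $\Phi$ of dimension $2d$.
Convolution with $\nabla^2\Phi$ is bounded on $L^2$. With
$\delta'=\delta+\epsilon/k$ we therefore have
\begin{equation}\label{close}
u-\tilde u=O(\delta'),\qquad \nabla(u-\tilde u)=O(k\delta'),\qquad
\Delta_i\tilde u=O(k^2\delta').
\end{equation}
Apply~\eqref{slow} to $\tilde u$, and use $T=\nabla^h+O(\epsilon)\nabla$. This
gives $T\tilde u=O(k(\vartheta\eta)^{1/2})$. By~\eqref{close} the same holds
for $Tu$, and so
\begin{equation}\label{firstlevel}
T\tilde u,\ k^{-1}\nabla T\tilde u=O(k(\vartheta\eta)^{1/2}).
\end{equation}

\emph{Second smoothing.} Put $\lambda=k\eta^{1/2}$ and
\[v(x,y)=\int\tilde u(x+w,y+w)\phi_\lambda(w)\,dw.\]
Since $\abs{T\varrho}\lesssim\epsilon$, these translations change $\varrho$
by $\lesssim\vartheta^{1/2}/k$, so they respect our norms.
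By~\eqref{close} and~\eqref{firstlevel}, $u-v=O(\vartheta^{1/2})$. To
estimate $\Delta_iv$, apply both smoothings to~\eqref{cutoffeq}, and use
Lemma~\ref{structure} to write
\[Vu=V(u-\tilde u)+V_0\tilde u
+\tau^{-1}\sum_l(T_lV_l\tilde u-V_lT_l\tilde u).\]
The first two terms contribute $O(k^2\delta\delta')$. In the third we move
$T_l$ onto $\phi_\lambda$, and get $O(k\delta\lambda)$. The fourth
contributes $O(k^2\delta(\vartheta\eta)^{1/2})$ by~\eqref{firstlevel}. In
view of~\eqref{small},
\[\Delta_iv=O(\vartheta^{1/2}\eta k^{3/2}).\]
Now~\eqref{slow} shows that $Y_-v$ and $\nabla^\perp v$ are
$O(\vartheta^{1/2}k)$.

Finally take the plus sign in~\eqref{energy}. The coefficient of $W'$ is
$\frac12(Y_+v)^2-\frac12(Y_-v)^2-\abs{\nabla^\perp v}^2$, and the other
integrals are $\lesssim k^{5/2}$. Since $k\geq1/\vartheta$, it follows that
$\nabla v=O(\vartheta^{1/4}k)$. Hardy's inequality along the rays from $y$
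gives $v=O(\vartheta^{1/4})$. Thus $u=O(\vartheta^{1/4})$, as required.
\end{proof}

\begin{theorem}\label{growth}
Let $K$ be the kernel of Theorem~\ref{offdiagonal}, and let $c_1>0$. For
$x\neq y$ in some neighborhood of the origin,
\[\abs{K(x,y)}\leq\exp(c_1\log^2\abs{x-y}).\]
\end{theorem}
\begin{proof}
We choose $R$ large, $\vartheta$ small, $\ell$ small and $\mu$ large, in this
order. In~\eqref{metric} we take $a=\vartheta\ell$ and
$\ell_0=3e^{-\mu}\ell$. Cover $\cC=\cB\cap\{y_d\leq3\ell\}$ by cells $Q$
centered in $\cC$ whose doubles have bounded overlap. For small $\ell$,
Lemma~\ref{shell} applies to all of them. Moreover all the $4Q$ lie in a
fixed ball $\cO_1$, such that $K$ is defined off the diagonal near
$\bar\cO_1\times\bar\cO_1$. Put
\[\cE(r)=\int_{x\in\cO_1,\ y\in\cC,\ \varrho_\nu>r}\abs K^2.\]
On $\cC$ we have $-\mu\nu\leq s\leq\log4$, so $t$ and $\eta$ are
$\gtrsim e^{-\mu\nu}$. A point $y\in2Q\setminus\cC$ either lies outside
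$\cB$, in which case $K=G_1$, or has $t\geq a$. In both cases
$\abs K\lesssim e^{(d-2)\mu\nu}$ for $1\leq\varrho\leq R$. Summing
Lemma~\ref{shell} over the cells, we get
\begin{multline}\label{summed}
\cE(r)-\cE(r+1/k)\leq C_R\vartheta^{1/2}
\sum_{-1\leq j\leq k(R-r)}(2+j)^{40}\cE(r+j/k)\\
+Ck^{40}e^{2d\mu\nu}(\cE(R/2)+1),
\end{multline}
where $C$ does not depend on $\nu$, $k$ or $r$.

Let $N=2R\nu/\vartheta$, and let $r$ maximize $(r-1)^N\cE(r)$ on $[1,R]$. We
may assume that the maximum is positive. Suppose that $r\leq R/4$, and take
$k=N/(2(r-1))$. Then $\cE(r+j/k)\leq(1+2j/N)^{-N}\cE(r)$. So the left side
of~\eqref{summed} is at least $\cE(r)/2$, and the sum on the right is
absorbed if $\vartheta$ is small. Whether or not $r\leq R/4$, we conclude
that
\[\cE(2)\leq CR^NN^{40}e^{2d\mu\nu}(\cE(R/4)+1)
\leq Ce^{3d\mu\nu}(\cE(R/4)+1),\]
provided that $\mu$ is large in terms of $R$ and $\vartheta$.

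Let $I(\nu)$ be $1$ plus the integral of $\abs K^2$ over $x\in\cO_1$,
$y\in\cC$, $\abs{x-y}>4t_\nu(y)$. Differentiating~\eqref{metric} gives
$\abs{\pd_\nu\log t_\nu}\leq\abs s/\nu\leq\mu$ on $\cC$. Also $\varrho_\nu$
and $\abs{x-y}/t_\nu(y)$ agree within a factor of $2$ as long as one of them
is at most $R$. Hence
\[I(\nu)\leq Ce^{3d\mu\nu}\,I\big(\nu-\mu^{-1}\log(R/32)\big).\]
Iterating, we find that $\log I(\nu)\leq4d(\mu\nu)^2/\log(R/32)$ for large
$\nu$. For $y\in\cC$ with $y_d\leq\ell_0$ we have
$4t_\nu(y)\leq e^{-\mu\nu/2}$, and for $y\notin\cB$ we have $K=G_1$. If $R$
is large enough, the theorem now follows from interior estimates.
\end{proof}

\section{Proof of uniqueness}
We work in a small ball $\cO_2$ centered at the origin. If $u$ solves
$L_{\gamma_1}u=0$ near $y\in\cO_2$, define
\[\cT u(y)=\int\gamma_1(x)\big(u\nabla_1K-K\nabla u\big)\cdot\nabla\chi\,dx,\]
where $\chi$ is a cutoff equal to $1$ near $y$ and supported close to $y$.
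The integral does not depend on $\chi$. Thus $\cT u$ solves
$L_{\gamma_2}\cT u=0$ on the domain of $u$, and $\cT u=u$ outside $\cB$.
Exchanging $x$ and $y$, we get an operator $\cT'$ in the other direction.
Unique continuation gives
\begin{equation}\label{transfer}
\cT1=1,\qquad \cT'\cT u=u,\qquad K(x,y)=\cT(G_1(x,\cdot))(y).
\end{equation}
For the last identity, use unique continuation in $y$ when $x\notin\cB$, and
then in $x$. The second is obtained first for solutions in $\cO_2$. It
extends to solutions in smaller balls because these are locally uniform
limits of solutions in $\cO_2$; this Runge property follows from unique
continuation by duality~\cite{Lax}.

\begin{lemma}\label{identity}
We have $\gamma_1=\gamma_2$ near the origin.
\end{lemma}
\begin{proof}
Let $M(y,r)\geq1$ be the supremum of $\abs{\cT u(y)}$ over solutions with
$\abs u\leq1$ in $B(y,r)$. We claim that $M(y_0,r)\leq r^{-1/2}$ for $y_0$
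near the origin and $r$ small. Applying this to $u-u(y_0)$ and letting
$r\to0$ gives $\cT u=u$. Then $K=G_1$ near the origin by~\eqref{transfer},
and $K=G_2$ by symmetry. Since $\abs{x-y}^{d-2}G_j(x,y)$ tends to a
dimensional constant times $1/\gamma_j(y)$ as $x\to y$, the lemma follows.

Suppose that $M(y_0,r)>r^{-1/2}$ for some small $r$. In exponents, $c$ and
$C$ denote positive constants depending only on $d$. Put
$k=c_2\log(1/r)$, where $c_2=c_2(d)$ is small, and use
Theorem~\ref{growth} with $c_1=c_2/100$. Start from $(y_1,\rho)=(y_0,r)$.
Whenever some $y$ with $\abs{y-y_1}\leq\rho^{1/2}$ has
$M(y,\rho/100)>e^kM(y_1,\rho)$, replace $(y_1,\rho)$ by $(y,\rho/100)$. By
Theorem~\ref{growth}, this stops before $\rho<r^2$. Let $(y_1,\rho)$ be the
final pair, and let $M=M(y_1,\rho)>r^{-1/2}$. Rescale $B(y_1,\rho)$ to the
unit ball, and set
\[\cK(x,y)=\rho^{d-2}M^{-1}K(y_1+\rho x,y_1+\rho y).\]
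By~\eqref{transfer}, $\abs\cK\lesssim e^k$ for $\abs{x-y}\geq1/50$ and
$\abs x,\abs y\leq\rho^{-1/2}$. The rescaled conductivities have
$C^{0,1/2}$ seminorms $\lesssim\rho^{1/2}$.

We first show that $\cK$ is almost a function of $z=x-y$. Let $\tilde\cK$ be
its radial mollification at a small fixed scale. Freezing the coefficients,
we see that $\cK-\tilde\cK$ and all derivatives of $\Delta_i\tilde\cK$ are
pointwise $\lesssim e^k\rho^{1/2}$ for $\abs z\geq1/20$. In the variables $z$
and $w=(x+y)/2$ we have $T=\nabla_w$ and
$\Delta_1-\Delta_2=2\nabla_w\cdot\nabla_z$. For compactly supported $f$,
multiplying by $z\cdot Tf$ and integrating over $\{\abs z>\sigma\}$ gives
\[\norm{Tf}_{L^2(\abs z>\sigma)}\leq
\norm{\,\abs z(\Delta_1-\Delta_2)f}_{L^2(\abs z>\sigma)},\]
because the boundary term has a favorable sign. Apply this to
$T^j\tilde\cK$, cut off to $\abs w,\abs z<R$. The commutator with the cutoff
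is controlled by interior estimates on balls of radius comparable to
$\abs z$. On a slightly smaller region we get
\[\norm{T^{j+1}\tilde\cK}_{L^2}\lesssim
R^{-1}\norm{T^j\tilde\cK}_{L^2}+R^Ce^k\rho^{1/2}.\]
Iterate this $d+1$ times, with $R$ a small power of $1/\rho$. By interior
estimates, $\abs{T^{d+1}\tilde\cK}\lesssim e^k/R$ for $\abs z\geq1/5$ and
$\abs w,\abs z$ less than a fixed fraction of $R$. Interpolating with
$\abs{\tilde\cK}\lesssim e^k$ gives $\abs{T\tilde\cK}\lesssim e^k\rho^c$. With
$\cK_0(z)=\tilde\cK(z,0)$ we therefore have
\[\cK(x,y)=\cK_0(x-y)+O(e^k\rho^c)\qquad
(\abs x,\abs y\leq10,\ \abs{x-y}\geq1/5).\]

Fix a radial $\chi\in C_0^\infty(B_{1/2})$ equal to $1$ on $B_{1/4}$, and set
$F=2\div(\cK_0\nabla\chi)-\cK_0\Delta\chi$, so that $\abs F\lesssim e^k$.
Freezing the coefficients in the definitions of $\cT$ and $\cT'$, we find
that for $\abs x,\abs y\leq3$,
\begin{equation}\label{convolution}
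\begin{aligned}
\cT u(y)&=M\gamma_1(y_1)\Big(\int F(z)u(y+z)\,dz
+O\big(e^k\rho^c\sup_{B(y,1)}\abs u\big)\Big),\\
\cT'v(x)&=M\gamma_2(y_1)\Big(\int F(z)v(x-z)\,dz
+O\big(e^k\rho^c\sup_{B(x,1)}\abs v\big)\Big).
\end{aligned}
\end{equation}
Let $\sigma(\zeta)=\int F(z)e^{\zeta\cdot z}dz$. If $\zeta$ is null and
$\abs\zeta\leq2k$, there is a solution
$u=e^{\zeta\cdot x}+O(e^{Ck}\rho^{1/2})$ in $B_5$. Then $\cT'\cT u(0)=u(0)$,
\eqref{convolution} and $M^{-2}<r$ give
\[\abs{\sigma(\zeta)\sigma(-\zeta)}\leq e^{Ck}r^c.\]
For $\abs\zeta\leq k$, the function $\log\abs{\sigma(\lambda\zeta)}$ is
subharmonic and at most $Ck$ in the disc $\abs\lambda\leq2$. Its mean over the
boundary is at most $Ck+c\log r$. The Poisson formula at $\lambda=1$ yields
$\abs{\sigma(\zeta)}\leq e^{Ck}r^c$. By Cauchy's estimates,
\begin{equation}\label{moments}
\Big\lvert\int F(z)(\zeta\cdot z)^j\,dz\Big\rvert\leq e^{Ck}r^c\qquad
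(\zeta\text{ null},\ \abs\zeta=1,\ j\leq10k).
\end{equation}

By the definition of $M$ and~\eqref{convolution}, some solution with
$\abs u\leq1$ in $B_1$ has $\abs{\int Fu}\gtrsim1$. Up to $O(\rho^{1/2})$ we
may replace $u$ by a bounded harmonic function in $B_{3/4}$, which we expand
in homogeneous harmonic polynomials $p_j$. On $B_{1/2}$ we have
$\abs{p_j}\lesssim(1+j)^d(2/3)^j$, so the terms with $j>10k$ contribute
$o(1)$ as $r\to0$. By Laplace's formula, the zonal harmonic with pole
$\omega$ and value $1$ there is the mean of
$(z\cdot\omega+iz\cdot\omega')^j$ over unit vectors $\omega'\perp\omega$. So
$p_j$ is a superposition of the polynomials in~\eqref{moments}, with total
mass at most $C^{j+1}$. The terms with $j\leq10k$ thus contribute at most
$e^{Ck}r^c$, which tends to zero if $c_2$ is small. This contradiction proves
the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
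We first recall why $\gamma_1=\gamma_2$ on $\Gamma$. Let $p\in\Gamma$. Take
$f_n$ supported in $\Gamma\cap B(p,r)$, with unit norm and tending weakly to
zero in $H^{1/2}$. The corresponding solutions for $\gamma_1$ tend to zero in
$L^2$, and their energies are bounded below. Cut them off to $B(p,2r)$ and
use them as competitors for the energy of $\gamma_2$. This gives
$\sup_{\Omega\cap B(p,2r)}\gamma_2/\gamma_1\geq1$. Now let $r\to0$ and use
symmetry.

Let $B_0$ be a ball centered on $\Gamma$ with
$\bar B_0\cap\pd\Omega\subset\Gamma$. Extend both conductivities to
$B_0\setminus\Omega$ by the same positive $C^{0,1/2}$ extension of $\gamma_1$.
They are then locally $C^{0,1/2}$ in $\tilde\Omega=\Omega\cup B_0$. Let $G_j$
be the Dirichlet Green functions of $\tilde\Omega$. Suppose that
$u\in H_0^1(\tilde\Omega)$ solves the first equation with a source in
$B_0\setminus\bar\Omega$. Its trace on $\pd\Omega$ is supported in $\Gamma$.
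Replace $u$ in $\Omega$ by the solution for $\gamma_2$ with the same trace.
Since $\Lambda^\Gamma_{\gamma_1}=\Lambda^\Gamma_{\gamma_2}$, the result solves
the second equation with the same source. Hence $G_1=G_2$ in
$(B_0\setminus\bar\Omega)^2$.

Let $U$ be a component of the interior of
$\{\gamma_1=\gamma_2\}\subset\tilde\Omega$ that meets
$B_0\setminus\bar\Omega$. By unique continuation in each variable, $G_1=G_2$
in $U\times U$. If $U\neq\tilde\Omega$, there is a ball $U_0\subset U$ whose
boundary contains a point $p\in\tilde\Omega\setminus U$. Choose a M\"obius map
$\Xi$ that takes $0$ to $p$ and the exterior of $\cB$ to $U_0$. It can be
written as an inversion centered at $4e_d$, followed by a dilation by an
arbitrarily small factor, followed by a fixed M\"obius map. So we may make
$\abs{\Xi'}$ as small as we wish on $\cO$. The conductivities pull back to
$\abs{\Xi'}^{d-2}\gamma_j\circ\Xi$, which satisfy~\eqref{standing}. The first
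factor is smooth, so $\kappa$ is small at small distances. By
Lemma~\ref{identity}, $\gamma_1=\gamma_2$ near $p$. This contradicts
$p\notin U$.
\end{proof}

\section{A counterexample}
Theorem~\ref{sharp} will follow from a failure of unique continuation. In
this section the variables are
$(x_1,x_2,t)\in(\R/2\pi\mathbb Z)^2\times\R$.

\begin{theorem}\label{noucp}
There are $t_1<t_\infty$, a uniformly positive
$\gamma\in\bigcap_{\alpha<1/2}C^{0,\alpha}$, and a solution $u$ of
$L_\gamma u=0$ in $\{t>t_1\}$, such that $u=0$ for $t\geq t_\infty$, but $u$
does not vanish identically near any point of $\{t=t_\infty\}$.
\end{theorem}

All functions will be even in $x_1$ and in $x_2$. Under translation by
$(\pi,\pi,0)$, conductivities will be invariant, while solutions and sources
will change sign. In particular these have no zero frequency in $x$.
Starting from a large odd $k_0$ and $t_0=0$, choose odd integers $k_j$ and
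times $t_j$ with
\[\delta_j=k_j^{-1/2}\log^2k_j,\qquad k_{j+1}=k_j(1+\delta_j/8)+O(1),\qquad
t_{j+1}=t_j+k_j^{-1/2}.\]
The limit $t_\infty$ of $t_j$ is finite, by comparison with
$\int dk/(k\log^2k)$. Let
\[m_j=e^{-k_j(t-t_j)}\cos k_jx_{i(j)},\qquad
I_j=\{\abs{t-t_j}\leq1/k_j\},\]
where $i(j)$ alternates between $1$ and $2$. We will pass from $m_j$ to
$m_{j+1}$ up to a small error, and remove the error by changing the
conductivity in the layers $I_j$. The second step uses the following lemma.

\begin{lemma}\label{control}
Let $\mathcal H_j$ be the space of harmonic functions with the symmetries
above and with frequencies $\abs\xi\leq20k_j$ in $x$. Let $I_j'$ be the middle
half of $I_j$. For $\varphi\in\mathcal H_j$,
\[\norm\varphi_{L^2(I_j)}\leq k_j^C
\norm{\nabla m_j\cdot\nabla\varphi}_{L^2(I_j')}.\]
\end{lemma}
\begin{proof}
Take $t_j=0$, $i(j)=1$ and $k=k_j$, and fix the frequency $\xi_2$. Write
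$\varphi=\sum\varphi_n(t)e^{inx_1}e^{i\xi_2x_2}$, where $\varphi_n$ is a
combination of $e^{\pm\abs\xi t}$ with $\xi=(n,\xi_2)$. The $n$th coefficient
of $-2k^{-1}e^{kt}\nabla m_j\cdot\nabla\varphi$ is
\[(\pd_t+n-k)\varphi_{n-k}+(\pd_t-n-k)\varphi_{n+k}.\]
On an interval of length $1/k$, the exponentials that occur are linearly
independent with constants polynomial in $k$. If $\xi_2\neq0$, then $\pd_t+n$
acts on $\varphi_n$ with eigenvalues $n\pm\abs\xi$, of size $\gtrsim1/k$. So we
recover every $\varphi_n$ from the highest frequencies downward, in a bounded
number of steps. If $\xi_2=0$, then $\varphi_n=p_ne^{nt}+p_{-n}e^{-nt}$ by
evenness, and the coefficient above equals
\[2(n-k)p_{n-k}e^{(n-k)t}+2(-n-k)p_{-n-k}e^{(-n-k)t}.\]
The two exponents are distinct integers if $n\neq0$, and the two terms are
equal if $n=0$. So every $p_n$ is controlled.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{noucp}]
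Consider the interval $[t_j,t_{j+1}]$. Shift $t_j$ to $0$, suppose that
$i(j)=1$, and write $k=k_j$, $k'=k_{j+1}$, $\delta=\delta_j$. Fix a
nonnegative $\chi\in C_0^\infty(\frac13,\frac23)$ with integral one. On this
interval we set
\[\gamma_0=\exp(\sigma(t)\sin^2kx_1),\qquad \sigma(t)=\delta\chi(k^{1/2}t).\]
For the moment extend $\gamma_0$ by $1$. Let $U,U'$ be the decaying solutions
in $\{t>-k^{-1/2}\}$ with boundary values $e^{-kt}\cos kx_1$ and
$e^{-k't}\cos k'x_2$. By symmetry, $U$ is independent of $x_2$ and vanishes
where $\cos kx_1=0$. Also $U'=w(x_1,t)\cos k'x_2$, where $w$ has period
$\pi/k$ in $x_1$.

The function $\omega=\cos kx_1+\frac\sigma{16}\cos3kx_1$ satisfies
\[\gamma_0^{-1}\pd_1(\gamma_0\pd_1\omega)
=-k^2(1+\sigma/2+O(\delta^2))\,\omega,\]
and $\abs{\sigma'}\lesssim k\delta^2$. Put $b(t)=Ck\delta^2(t+k^{-1/2})$ with
$C$ large. Then
\[\omega\exp\Big(-kt-\frac k4\int_0^t\sigma+b(t)\Big)\]
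is a supersolution in $\{\abs{kx_1}<\pi/2\}$. Likewise $e^{-k't\pm b(t)}$ are
barriers for $\div(\gamma_0\nabla w)=k'^2\gamma_0w$. For $t\leq2k^{-1/2}$ we
have $b=o(1)$, and so
\[\abs U\leq2\exp\Big(-kt-\frac k4\int_0^t\sigma\Big),\qquad
w=(1+o(1))e^{-k't}.\]

Near $t=0$ we have $U=m_j+O(e^{-\sqrt k/4})$, by the maximum principle in
$\{t<k^{-1/2}/3\}$. Near $t=k^{-1/2}$, the function $U'$ is a multiple of
$m_{j+1}$ up to a relative error $O(e^{-\sqrt k/4})$, since its other
frequencies are at least $\sqrt5k$. Over the whole interval,
\[\frac k4\int\sigma=\frac14\log^2k,\qquad
(k'-k)k^{-1/2}=\frac18\log^2k+o(1).\]
So we can define $a_j>0$ recursively, with $a_0=1$, in such a way that
\[u_0=a_j\big(U+e^{-\frac1{16}\log^2k}\,U'\big)\]
equals $a_l\big(m_l+O(e^{-\frac1{16}\log^2k})\big)$ on $2I_l$, for both $l=j$
and $l=j+1$. Here $e^{-2\sqrt k}\leq a_{j+1}/a_j\leq e^{-\sqrt k}$.

Join these pieces by cutoffs in the layers $I_j$, $j\geq1$, and put
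$\varepsilon_j=a_j\exp(-\frac1{20}\log^2k_j)$. Then $L_{\gamma_0}u_0$ is
supported in the layers. On $I_j$, both $L_{\gamma_0}u_0$ and
$\nabla(u_0-a_jm_j)$ are at most $\varepsilon_j/k_j$.

We next solve the linearized equation approximately. Let $f_j\in H^{-1}$, in
the usual norm, be supported in $I_j$. Let $\chi_j(t)$ be a cutoff supported
in $I_j$ and equal to $1$ on $I_j'$. By Lemma~\ref{control} and the Riesz
theorem, there is $h_j=\chi_j\nabla m_j\cdot\nabla\varphi$, with
$\varphi\in\mathcal H_j$, such that
\[f_j-\div(h_ja_j\nabla m_j)\ \text{ annihilates }\mathcal H_j,\qquad
a_j\norm{h_j}_{C^1}\leq k_j^C\norm{f_j}.\]
Let $w^0\in H^1$ solve $\Delta w^0=f_j-\div(h_ja_j\nabla m_j)$. Outside $I_j$
it contains only frequencies above $20k_j$. Its $H^1$ norm over
$\{\abs{t-t_j}\geq k_j^{-1/2}/3\}$ is therefore at most
$e^{-6\sqrt{k_j}}\norm{f_j}$. Solve
\[L_{\gamma_0}w^1=-\div((\gamma_0-1)\nabla w^0)\]
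with zero boundary values on the smallest slab containing $I_{j-1}$ and
$I_{j+1}$. Let $w_j$ be $w^0+w^1$, cut off to zero within those two layers.
Then $\norm{w_j}_{H^1}\leq k_j^C\norm{f_j}$, and
\[L_{\gamma_0}w_j+\div(h_ja_j\nabla m_j)=f_j+f_j',\]
where $f_j'$ is supported in $I_{j-1}\cup I_{j+1}$. Both $f_j'$ and the
restriction of $w_j$ to these layers have norm at most
$e^{-5\sqrt{k_j}}\norm{f_j}$.

Give $f=\sum_{j\geq1}f_j$ the norm $\sup_j\norm{f_j}/\varepsilon_j$. Let
$h,w,f'$ be the corresponding sums, which are linear in $f$; we discard the
part of $f'$ in $I_0$. The equation $L_{\gamma_0+h}(u_0+w)=0$ in $\{t>t_1\}$
holds if
\[f=-L_{\gamma_0}u_0-f'-\sum_j\div\big(h_j\nabla(u_0-a_jm_j+w)\big).\]
We have $\varepsilon_{j+1}\geq e^{-3\sqrt{k_j}}\varepsilon_j$, and
$\varepsilon_j/a_j$ decays faster than any power of $k_j$. So for large $k_0$
the right side is a contraction of the unit ball. Take its fixed point, and
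set $\gamma=\gamma_0+h$ and $u=u_0+w$. Extend them by $1$ and $0$ to
$\{t\geq t_\infty\}$.

On $[t_j,t_{j+1}]$ we have $\abs{\gamma-1}\lesssim\delta_j$ and
$\abs{\nabla\gamma}\lesssim k_j\delta_j$, and $\gamma=1$ on a subinterval.
Hence $\gamma\in C^{0,\alpha}$ for all $\alpha<1/2$. The $H^1$ norm of $u$
there is at most $k_j^Ca_j$, so $u$ is a weak solution across $t=t_\infty$.
Finally $\norm{u-a_jm_j}_{L^2(I_j)}\leq k_j^C\varepsilon_j$, so $u$ does not
vanish identically near any point of that surface.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{sharp}]
Regard the functions of Theorem~\ref{noucp} as functions on $\R^d$ that do not
depend on the other variables. Choose a small ball $B$ centered on
$\pd\Omega$, with $\bar B\cap\bar\Gamma=\emptyset$. Its boundary meets $\Omega$
and contains a point $q\notin\bar\Omega$. Take a M\"obius map that sends $q$ to
infinity and $B$ to $\{t<t_\infty\}$. After composing with a dilation, it sends
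$\bar\Omega$ into $\{t>t_1\}$. Pulling back, we get a conductivity
$\gamma_1\in\bigcap_{\alpha<1/2}C^{0,\alpha}(\bar\Omega)$ and a solution
$u\in C^1(\bar\Omega)$ that vanishes near $\bar\Gamma$ but not identically.

Let $w=1+\varepsilon u$, with $\varepsilon>0$ so small that $w>0$, and put
$\gamma_2=w^2\gamma_1\neq\gamma_1$. If $v\in H^1(\Omega)$ has trace supported
in $\Gamma$, then $wv$ has the same trace, and
\[\int_\Omega\gamma_1\abs{\nabla(wv)}^2=\int_\Omega\gamma_2\abs{\nabla v}^2
+\int_\Omega\gamma_1\nabla w\cdot\nabla(wv^2).\]
The last integral vanishes, because $w$ is a solution, $\nabla w=0$ near
$\bar\Gamma$, and $v=0$ on the rest of the boundary. Minimizing over $v$ with a
given trace, we obtain $\Lambda_{\gamma_1}^\Gamma=\Lambda_{\gamma_2}^\Gamma$.
\end{proof}

\begin{thebibliography}{CJLT26b}
\bibitem[Bro96]{Bro} R. M. Brown, \emph{Global uniqueness in the
impedance-imaging problem for less regular conductivities}, SIAM J. Math. Anal.
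\textbf{27} (1996), 1049--1056.
\bibitem[Cal80]{Cal} A. P. Calder\'on, \emph{On an inverse boundary value
problem}, Seminar on Numerical Analysis and its Applications to Continuum
Physics, Soc. Brasil. Mat., Rio de Janeiro, 1980, 65--73.
\bibitem[CJLT26a]{CJLT1} L. Chen, Y. Jiang, H. Liu and L. Tao,
\emph{Determining $W^{1,n}$ conductivities for Calder\'on's problem in $\R^n$},
arXiv:2610.01529.
\bibitem[CJLT26b]{CJLT2} L. Chen, Y. Jiang, H. Liu and L. Tao,
\emph{Revisiting the borderline between visibility and invisibility in the
Calder\'on problem}, arXiv:2612.17170.
\bibitem[CR16]{CR} P. Caro and K. M. Rogers, \emph{Global uniqueness for the
Calder\'on problem with Lipschitz conductivities}, Forum Math. Pi \textbf{4}
(2016), e2.
\bibitem[DKN19]{DKN} T. Daud\'e, N. Kamran and F. Nicoleau, \emph{On
non-uniqueness for the anisotropic Calder\'on problem with partial data},
arXiv:1901.10467.
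\bibitem[Ehr61]{Ehr} L. Ehrenpreis, \emph{A new proof and an extension of
Hartogs' theorem}, Bull. Amer. Math. Soc. \textbf{67} (1961), 507--509.
\bibitem[Hab15]{Hab} B. Haberman, \emph{Uniqueness in Calder\'on's problem for
conductivities with unbounded gradient}, Comm. Math. Phys. \textbf{340} (2015),
639--659.
\bibitem[H\"or65]{Hor} L. H\"ormander, \emph{$L^2$ estimates and existence
theorems for the $\bar\pd$ operator}, Acta Math. \textbf{113} (1965), 89--152.
\bibitem[HT13]{HT} B. Haberman and D. Tataru, \emph{Uniqueness in Calder\'on's
problem with Lipschitz conductivities}, Duke Math. J. \textbf{162} (2013),
497--516.
\bibitem[Isa07]{Isa} V. Isakov, \emph{On uniqueness in the inverse conductivity
problem with local data}, Inverse Probl. Imaging \textbf{1} (2007), 95--105.
\bibitem[KSU07]{KSU} C. E. Kenig, J. Sj\"ostrand and G. Uhlmann, \emph{The
Calder\'on problem with partial data}, Ann. of Math. \textbf{165} (2007),
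567--591.
\bibitem[Lax56]{Lax} P. D. Lax, \emph{A stability theorem for solutions of
abstract differential equations, and its application to the study of the local
behavior of solutions of elliptic equations}, Comm. Pure Appl. Math. \textbf{9}
(1956), 747--766.
\bibitem[Liu26]{Liu} M. Liu, \emph{Boundary measurements and unique
continuation for scalar H\"older conductivities}, arXiv:2612.10207.
\bibitem[LU01]{LU} M. Lassas and G. Uhlmann, \emph{On determining a Riemannian
manifold from the Dirichlet-to-Neumann map}, Ann. Sci. \'Ecole Norm. Sup.
\textbf{34} (2001), 771--787.
\bibitem[Mil74]{Mil} K. Miller, \emph{Nonunique continuation for uniformly
parabolic and elliptic equations in self-adjoint divergence form with H\"older
continuous coefficients}, Arch. Rational Mech. Anal. \textbf{54} (1974),
105--117.
\bibitem[Ope26a]{OA1} OpenAI, \emph{Nonuniqueness for bounded measurable scalar
conductivities in three dimensions}, preprint, 23 September 2026,
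\texttt{github.com/openai/math}.
\bibitem[Ope26b]{OA2} OpenAI, \emph{Smooth anisotropic uniqueness in the
Calder\'on problem from one boundary patch}, preprint, 24 September 2026,
\texttt{github.com/openai/math}.
\bibitem[Pli63]{Pli} A. Pli\'s, \emph{On non-uniqueness in Cauchy problem for an
elliptic second order differential equation}, Bull. Acad. Polon. Sci.
\textbf{11} (1963), 95--100.
\bibitem[PPU03]{PPU} L. P\"aiv\"arinta, A. Panchenko and G. Uhlmann,
\emph{Complex geometrical optics solutions for Lipschitz conductivities}, Rev.
Mat. Iberoamericana \textbf{19} (2003), 57--72.
\bibitem[SU87]{SU} J. Sylvester and G. Uhlmann, \emph{A global uniqueness
theorem for an inverse boundary value problem}, Ann. of Math. \textbf{125}
(1987), 153--169.
\bibitem[Zwo12]{Zwo} M. Zworski, \emph{Semiclassical analysis}, Graduate
Studies in Mathematics, vol. 138, Amer. Math. Soc., 2012.
\end{thebibliography}
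\end{document}
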